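\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\TT}{\mathscr{T}}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dist}{dist}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{problem}[lemma]{Problem}

\begin{document}

\title{Density of Complex Tropical Currents\\ and of Extremal Currents}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Demailly asked whether strongly positive closed currents are limits of effective analytic cycles, and Babaee and Huh gave a tropical counterexample. We show that the answer becomes positive when cycles are replaced by tropical currents. In every bidimension, each strongly positive closed current on $\CP^n$ is a limit of linear sections of tropical currents. On any projective manifold, a smooth closed strongly positive form is a limit of direct images of tropical currents if and only if its class is algebraic. The tropical form of Demailly's statement is therefore equivalent to the Hodge conjecture. We also prove that extremal currents are dense, and even generic, among the strongly positive closed currents on $\CP^n$, with a corresponding result on every compact K\"ahler manifold.
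\end{abstract}

\section{Introduction}

Let $X$ be a projective manifold of dimension $n$, let $1\le p\le n-1$, and let $SPC^p(X)$ be the cone of strongly positive closed currents of bidimension $(p,p)$. Lelong \cite{Lel} proved that an irreducible subvariety spans an extremal ray of this cone, and asked whether there are other extremal rays. Demailly \cite{Dem82} found one on $\CP^2$. He then asked whether every current in $SPC^p(X)$ whose class is a real combination of Hodge classes is at least a weak limit of effective cycles with real coefficients. He proved this for $p=n-1$, and showed that in general it would imply the Hodge conjecture. Without the positivity requirements, the statement is equivalent to the Hodge conjecture \cite[Chapter 13]{Dem12}.

Babaee \cite{Bab} recognized Demailly's extremal current as the first member of a large family, the \textbf{tropical currents} attached to tropical cycles, and gave a criterion for their extremality. With these currents, Babaee and Huh \cite{BH} answered Demailly's question in the negative on a toric fourfold. Adiprasito and Babaee \cite{AB} extended this to all $2\le p\le n-2$. Two basic questions remain. If cycles do not generate the cone, which currents do? And how large is the set of extremal rays? We know of no earlier answer to either for $2\le p\le n-2$, even on $\CP^n$.

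By a tropical current on $X$ we mean the pull-back of the current of a tropical cycle under a rational map from $X$ to a torus $(\CC^*)^N$. The cycle has real weights, and these are required to be non-negative near the amoeba of $X$ (Definition \ref{def-trop}). Such a current is built from finitely many families of pieces of algebraic varieties.

\begin{theorem}\label{A}
Let $T$ be a smooth closed strongly positive form of bidimension $(p,p)$ on a projective manifold $X$.
\begin{enumerate}
\item If the class of $T$ is a real polynomial in divisor classes, then $T$ is a weak limit of tropical currents on $X$.
\item The form $T$ is a weak limit of direct images of tropical currents, under morphisms of projective manifolds $X'\to X$, if and only if its class is a real combination of classes of subvarieties.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{B}
Let $X$ be a compact connected K\"ahler manifold. In the weak closure of the set of smooth closed strongly positive forms of bidimension $(p,p)$ and mass one, the currents that are extremal in $SPC^p(X)$ form a dense $G_\delta$.
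\end{theorem}

On projective space, and on any homogeneous projective manifold, every current in $SPC^p(X)$ is a limit of smooth ones. Thus \emph{tropical currents are dense in $SPC^p(\CP^n)$, and so are extremal currents}. A single linear embedding $\CP^n\to\CP^N$ serves for all the tropical approximations (Corollary \ref{cor-Pn}). Theorem \ref{A} also restores the link that Demailly sought between positive approximation and the Hodge conjecture (Corollary \ref{cor-Hodge}), although it proves no new case of that conjecture.

It is easy to approximate a form by a \emph{difference} of tropical currents. The difficulty is to cancel the negative part. We place all the pieces on one fine mesh, and show that every linear relation among their tangent planes can be realized by a tropical cycle whose pull-back tends to zero. For Theorem \ref{B}, we insert into a given form a fine periodic structure which forces all of its closed parts to be nearly proportional to it.

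Several ingredients come from elsewhere. Pulling back objects from $\RR^N$ by logarithms of rational functions is the method of \cite{Lag,CLD,GK}, and slices of tropical currents are studied in \cite{BD}. We use Nash's decomposition of a metric into squares \cite{Nash}, and periodic correctors and two-scale limits from homogenization \cite{All}. Our way of linking planes that meet in codimension one is modelled on the extremality criterion of \cite{Bab}.

Section 2 collects facts about currents. In Section 3 we discretize smooth functions by tropical ones. Theorem \ref{A} is proved in Section 4. Theorem \ref{B} is proved in Section 5, first for sums of two planes, then for constant forms, and then in general. Section 6 contains the applications and some open problems.

\section{Currents}

We put $q=n-p$ and $dd^c=\frac{i}{\pi}\partial\bar\partial$. From now on \textbf{positive} means strongly positive. A $(q,q)$-form is thus positive at a point if it is a sum of forms $\bigwedge_{j=1}^q iv_j\wedge\bar v_j$ with $v_j$ of type $(1,0)$. It is \textbf{strictly positive} if it lies in the interior of this cone. We write $S\le T$ if $T-S$ is positive, and call $S$ a \textbf{part} of $T$ if $S$ is closed and $0\le S\le T$. A non-zero $T\in SPC^p(X)$ is \textbf{extremal} if all its parts are multiples of $T$.

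For a K\"ahler form $\omega$, the mass of $T$ is $\|T\|=\int T\wedge\omega^p$. The currents of mass one in $SPC^p(X)$ form a compact convex metrizable set, whose extreme points are the extremal currents of mass one. We use three standard results.

\begin{itemize}
\item \emph{Bedford--Taylor products} \cite[Chapter III]{DemBook}. For continuous plurisubharmonic (psh) functions $u_j$, the current $dd^cu_1\wedge\dots\wedge dd^cu_q$ is positive and closed, gives no mass to proper analytic subsets, and is continuous under locally uniform convergence. The product extends multilinearly to differences of such functions.
\item \emph{Support theorems} \cite[III.2]{DemBook}. A normal current of bidimension $(r,r)$ supported on a real submanifold of Cauchy--Riemann dimension less than $r$ vanishes. An irreducible subvariety is extremal.
\item \emph{Milman's theorem} \cite{Phe}. If a compact convex set is the closed convex hull of a subset, then its extreme points lie in the closure of that subset.
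\end{itemize}

\begin{lemma}\label{linalg}
Let $H$ be the space of real $(1,1)$-forms on $\CC^n$. The product map from $\Sym^qH$ to the real $(q,q)$-forms is onto. Its kernel is the degree $q$ part of the ideal generated by the squares of the elements $iv\wedge\bar v$.
\end{lemma}

\begin{proof}
Write $H\otimes\CC=E\otimes\bar E$, where $E$ is the space of $(1,0)$-forms. By polarization, the complex span of the squares contains all the elements
\[
(v\otimes\bar w)(v'\otimes\bar w')+(v\otimes\bar w')(v'\otimes\bar w).
\]
Modulo these, $\prod_j(v_j\otimes\bar w_j)$ is alternating in the $\bar w_j$, hence also in the $v_j$. So the quotient by the ideal is a quotient of $\bigwedge^qE\otimes\bigwedge^q\bar E$. The product map sends it onto that space.
\end{proof}

\section{Tropical cycles}

Let $M\simeq\ZZ^N$ be the lattice of monomials $z^m$ on $(\CC^*)^N$, and let $W=\Hom(M,\RR)$. We write $h_m$ for the linear function on $W$ defined by $m$, so that $h_m\circ\Log=\log|z^m|$.

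Let $\sigma\subset W$ be a rational polyhedron of codimension $q$. Let $m_1,\dots,m_q$ be a basis of the lattice of those $m$ for which $h_m$ is constant on $\sigma$, and let $a_1,\dots,a_q$ be the constants. Following \cite{Bab,BH}, set
\[
\TT_\sigma=\mathbf 1_{\Log^{-1}(\sigma)}\int_{(S^1)^q}\big[z^{m_1}=e^{a_1}\theta_1,\ \dots,\ z^{m_q}=e^{a_q}\theta_q\big]\,d\theta .
\]
For a finite rational polyhedral complex $V$ of codimension $q$ with real weights $w(\sigma)$, put $\TT(V)=\sum w(\sigma)\TT_\sigma$. This current is closed if and only if $V$ is balanced, that is, a \textbf{tropical cycle} \cite{Bab,BH}.

A \textbf{PL function} is a real linear combination of tropical Laurent polynomials $\max_m(a_m+h_m)$. Any continuous function that is affine on the chambers of a finite hyperplane arrangement defined over $\mathbb Q$ is PL. The next lemma describes the usual stable intersection product (compare \cite{Lag,BD}).

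\begin{lemma}\label{product}
Let $\varphi_1,\dots,\varphi_q$ be PL functions, affine on the cells of a rational polyhedral subdivision of $W$. There is a tropical cycle $\varphi_1\cdots\varphi_q$ on its skeleton of codimension $q$ such that
\[
\TT(\varphi_1\cdots\varphi_q)=dd^c(\varphi_1\circ\Log)\wedge\dots\wedge dd^c(\varphi_q\circ\Log).
\]
The weight of a cell depends multilinearly on the germs of the $\varphi_j$, modulo affine functions, at any point of its relative interior. It is non-negative if the germs are convex. If $\varphi_j=\max(h_{m_j}-a_j,0)$ with independent $m_j$, the weight of the flat $\bigcap\{h_{m_j}=a_j\}$ is a positive integer.
\end{lemma}

\begin{proof}
Near the relative interior of a cell of codimension $r$, the $\varphi_j\circ\Log$ depend on only $r$ monomials, up to pluriharmonic functions. So the product vanishes there if $r<q$. If $r=q$, it is the pull-back of a rotation invariant measure on $(\CC^*)^q$ carried by one compact torus. It is then a multiple of $\TT_\sigma$, and this multiple has the stated properties. The difference between the product and the resulting sum of the $\TT_\sigma$ is normal. It is supported over the skeleton of codimension $q+1$, so it vanishes by the support theorem, applied stratum by stratum. Closedness gives the balancing condition.
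\end{proof}

All tropical cycles below are real linear combinations of such products.

\subsection{Marked functions and their discretization}

\begin{definition}
A \textbf{marked function} is a smooth function $u$ on $W$ together with a finite decomposition $\Hess u=\sum c_m\,m\otimes m$, where $m\in M\setminus\{0\}$ and the $c_m$ are smooth. We allow three kinds.
\begin{itemize}
\item[(a)] The $m$ lie in a direct summand $M'$ of $M$, and $u$ and the $c_m$ are compactly supported functions on the quotient $\Hom(M',\RR)$.
\item[(b)] The function $u=\psi(y)-y_{s_0}$ lives on such a quotient of the form $\RR^{\mathcal S}/\RR(1,\dots,1)$. Here $\psi$ is the convolution of $\max_{s\in\mathcal S}y_s$ with a smooth probability density supported in $[-\frac12,\frac12]^{\mathcal S}$. The marking is $c_{e_s-e_{s'}}=-\partial_s\partial_{s'}\psi$, with one term for each pair $\{s,s'\}$.
\item[(c)] We have $u=\varrho(h_m)$ and $c_m=\varrho''(h_m)$, where $\varrho''\ge0$ has compact support.
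\end{itemize}
The \textbf{symbol} of $u$ is $\sum c_mY_m$, where the $Y_m$ are commuting variables subject to $Y_m^2=0$. A \textbf{marked form} $\Psi$ is a formal real linear combination of products of $q$ marked functions. Its symbol $\sum_Is_IY_I$, with $I$ running over sets of $q$ elements of $M$, is obtained by multiplying out.
\end{definition}

In kind (b), $\psi$ does not depend on $y_s$ where $y_s<\max y-1$. In all three kinds $u$ has bounded derivatives of orders two and three, the $c_m$ are bounded and Lipschitz, and $h_m$ is bounded on the support of $c_m$. In kind (a) the function may have many markings, and this freedom is essential.

\begin{proposition}\label{mesh}
Let $\Psi$ be a marked form with symbol $\sum s_IY_I$. There are a finite set $\mathcal M\subset M$ and positive integers $C,C',D$ with the following properties. For a large integer $1/\varepsilon$, let $\mathcal W_\varepsilon$ be the arrangement of the hyperplanes $h_m=a$ with $m\in\mathcal M$, $a\in\frac{\varepsilon}{D}\ZZ$ and $|a|\le C$. Put
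\[
R_\varepsilon=\varepsilon\sum_{\{h_m=a\}\in\mathcal W_\varepsilon}\max(h_m-a,0).
\]
\begin{enumerate}
\item For each marked function $u$ in $\Psi$ there is a PL function $u_\varepsilon$, affine on the chambers of $\mathcal W_\varepsilon$, such that $|u_\varepsilon-u|\le C'\varepsilon^2$ and $u_\varepsilon+C'R_\varepsilon$ is convex.
\item Let $\Psi_\varepsilon$ be the tropical cycle obtained by replacing each $u$ with $u_\varepsilon$. Then
\[
V_\varepsilon=\Psi_\varepsilon+C'\varepsilon R_\varepsilon^{\,q}
\]
has non-negative weight on every closed cell that contains a point where all the $s_I$ are non-negative.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $Q$ be the piecewise linear interpolation of $t^2/2$ at the integers. Then $Q(t)=t^2/2+\pi(t)$ with $\pi$ periodic. The convex function $\varphi_m=\varepsilon^2Q(h_m/\varepsilon)$ bends along the walls $h_m\in\varepsilon\ZZ$, where its slope jumps by $\varepsilon m$.

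For each $u$, choose a periodic rational triangulation of the quotient on which it lives, refining the walls $h_m\in\ZZ$ for all $m$ in the marking. In kind (b) take the triangulation cut out by the walls $y_s-y_{s'}\in\ZZ$. In kind (c) take the integer intervals. Scale the triangulation by $\varepsilon$, and let $u_\varepsilon$ be the function that is affine on its simplices and agrees at the vertices with
\[
u+\varepsilon^2\sum c_m\,\pi(h_m/\varepsilon).
\]
In kind (a), $u_\varepsilon$ has compact support on the quotient. In kind (c), it is affine outside a fixed interval. In kind (b), the triangulation projects simplicially when a coordinate is forgotten. So $u_\varepsilon+y_{s_0}$ does not depend on $y_s$ where $y_s<\max y-2$. In each case $u_\varepsilon$ bends only along an arrangement $\mathcal W_\varepsilon$ of the stated form.

Fix $y\in W$. By Taylor's formula, at distance $O(\varepsilon)$ from $y$ the function we interpolate equals $\sum c_m(y)\varphi_m$ plus an affine function, up to $O(\varepsilon^3)$. The sum is affine on each simplex. Hence, near $y$,
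\begin{equation}\label{germ}
u_\varepsilon=\sum c_m(y)\varphi_m+\text{affine}+e,\qquad|\nabla e|=O(\varepsilon^2),
\end{equation}
uniformly in $y$. The jumps of the slope of $u_\varepsilon$ are thus $O(\varepsilon)$, and (1) follows.

Let $y$ lie in the relative interior of a cell $\sigma$ of codimension $q$. Up to translation, there are only finitely many possible germs of $\mathcal W_\varepsilon$ at $y$. So the multilinear forms of Lemma \ref{product} are uniformly bounded, and \eqref{germ} shows that the weight of $\sigma$ in $\Psi_\varepsilon$ is
\[
\sum_Is_I(y)\,w_I(\sigma)+O(\varepsilon^{q+1}).
\]
Here $w_I(\sigma)\ge0$ is the weight of $\prod_{m\in I}\varphi_m$. Products with a repeated factor $\varphi_m$ vanish. By continuity the formula holds for all $y$ in the closed cell. Finally, $\sigma$ lies on $q$ independent walls, so its weight in $R_\varepsilon^{\,q}$ is at least $\varepsilon^q$. This gives (2).
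\end{proof}

\section{Tropical currents on projective manifolds}

Let $X$ be projective and let $F:X\dashrightarrow(\CC^*)^N$ be a rational map, regular on a dense Zariski open set $U$. The set $\Log F(U)$ is the \textbf{amoeba}. We also write $h_m$ for the pluriharmonic function $\log|F^m|$ on $U$. For $V=\sum c\,\varphi_1\cdots\varphi_q$, define on $U$
\[
F^*\TT(V)=\sum c\;dd^c(\varphi_1\circ\Log F)\wedge\dots\wedge dd^c(\varphi_q\circ\Log F).
\]

\begin{lemma}\label{pullback}
The current $F^*\TT(V)$ depends only on $V$. It is positive if all the closed cells of $V$ that meet the amoeba have non-negative weight. Its extension by zero to $X$ is closed, and its class is a real combination of classes of subvarieties.
\end{lemma}

\begin{proof}
Let $\rho$ be a smooth probability measure on the group $(\CC^*)^N$, supported near the identity. The pull-back by $F$ of the smooth form $\int a^*\TT(V)\,d\rho(a)$ is $\int(aF)^*\TT(V)\,d\rho(a)$. This is clear for smooth potentials, and follows in general by approximation. As the support of $\rho$ shrinks, these forms converge to $F^*\TT(V)$ by Bedford--Taylor continuity. This proves the first two claims.

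For the last we may assume that the $\varphi_j$ are tropical Laurent polynomials. Choose a smooth modification $\tilde X\to X$ on which the monomials of each $\varphi_j$ define a morphism to a projective space. Then $dd^c(\varphi_j\circ\Log F)$ extends to $\tilde X$ as the curvature of a continuous psh metric on a line bundle. The product of these currents has no mass over $X\setminus U$, and its class is a product of divisor classes. Push it forward to $X$.
\end{proof}

\begin{definition}\label{def-trop}
A \textbf{tropical current} on $X$ is the extension by zero of a current $F^*\TT(V)$, where $V$ has non-negative weight on every closed cell that meets the amoeba.
\end{definition}

For $X=\CP^n$ and $F$ the identity, these are currents of \cite{Bab}. In general, after almost any translation of $V$, Fubini's theorem shows that $F^*\TT(V)$ is given by the formula for $\TT(V)$ with $z$ replaced by $F$.

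\subsection{Charts}\label{charts}

Fix very ample line bundles $L_0,\dots,L_k$ whose classes span the real divisor classes. Choose finite sets $\mathcal S_j$ of non-zero sections of $L_j$. Let $M$ be the direct sum of the lattices $\{m\in\ZZ^{\mathcal S_j}:\sum m_s=0\}$, let $F^m=\prod s^{m_s}$, and let $U$ be the set where no chosen section vanishes.

For $x\in X$, let $M_x\subset M$ consist of the monomials in those sections that do not vanish at $x$. Let $U_x$ be the set where none of those sections vanishes. We have a map
\[
\Log_x:U_x\longrightarrow W_x=\Hom(M_x,\RR).
\]
We choose the $\mathcal S_j$ so that the following hold for every $x$.
\begin{itemize}
\item[(C1)] The map $\Log_x$ is a closed embedding.
\item[(C2)] The $2$-jets at $x$ of the $h_m$, $m\in M_x$, span the $2$-jets of pluriharmonic functions modulo constants.
\end{itemize}

Here is why this is possible. Suppose that the chosen sections not vanishing at $x$ span each $H^0(X,L_j)$. Then $\Log_x$ is proper. Suppose also that the squares $|s|^2$ of those in $\mathcal S_0$ span the Hermitian forms on $H^0(X,L_0)^*$. Then $\Log_x$ is an injective immersion, because a point $z$ of a projective space is determined smoothly by the matrix $zz^*$ up to scale. For (C2), take affine coordinates centred at $x$ in the embedding given by $L_0$. For a linear form $\lambda$, the $2$-jet of $\log|1+\lambda|$ is $\mathrm{Re}(\lambda-\lambda^2/2)$, and these jets span. So finitely many sections meet all the requirements near a given point, and we conclude by compactness.

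From now on, marked functions of kind (a) live on one of the $W_x$, and those of kind (b) on one of the spaces $\RR^{\mathcal S_j}/\RR(1,\dots,1)$. Put $\beta_m=dd^c(h_m^2/2)$, a positive form of rank at most one, and put $\beta_I=\bigwedge_{m\in I}\beta_m$. For a marked function we have $dd^c(u\circ\Log F)=\sum c_m\beta_m$. So a marked form $\Psi$ defines on $U$ the closed form
\[
F^*\Psi=\sum s_I\beta_I .
\]
We call $\sum s_I\beta_I$ the \textbf{form of the symbol} $\sum s_IY_I$.

\begin{lemma}\label{limit}
If the coefficients of the symbol of $\Psi$ are non-negative on the amoeba, then $F^*\Psi$ has finite mass and its extension by zero is a weak limit of tropical currents.
\end{lemma}

\begin{proof}
By Proposition \ref{mesh}(2), the cycles $V_\varepsilon$ define tropical currents. Choose a smooth modification $\tilde X\to X$ on which every $F^m$, $m\in\mathcal M$, is a morphism to $\CP^1$. Near any point of $\tilde X$, each of the functions $R_\varepsilon\circ\Log F$ and $u_\varepsilon\circ\Log F$ differs by a pluriharmonic function on $U$ from a continuous function on $\tilde X$, and these continuous functions converge uniformly. Indeed, in kind (a) they extend by zero, by (C1). In kind (b) they locally involve only non-vanishing sections. The remaining ones are sums of functions of a single $h_m$, affine outside a fixed interval.

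The functions $R_\varepsilon$ and $u_\varepsilon+C'R_\varepsilon$ are convex, so their continuous extensions are psh. By Bedford--Taylor continuity on $\tilde X$, the extensions by zero of $F^*\TT(\Psi_\varepsilon)$ converge to that of $F^*\Psi$, and the currents $F^*\TT(R_\varepsilon^{\,q})$ have bounded mass. The lemma follows.
\end{proof}

\subsection{Realizing a linear relation}

The next lemma changes a symbol without changing the form. Fix $x\in X$ and a neighbourhood $O\Subset U_x$ of $x$ on which the $h_m$, $m\in M_x$, still span the pluriharmonic $2$-jets. Fix a basis $e_1,\dots,e_\nu$ of $M_x$, and a function $\theta\in C_c^\infty(U_x)$ with $0\le\theta\le1$ and $\theta=1$ on $O$. We identify $U_x$ with the closed submanifold $A=\Log_x(U_x)$ of $W_x$.

\begin{lemma}\label{relation}
Let $c_m\in C^\infty_c(O)$ be finitely many functions, indexed by $m\in M_x$, such that $\sum c_m\beta_m=0$. For every $\eta>0$ there is a marked function $u$ of kind (a) on $W_x$ that vanishes on $A$ and whose symbol on $A$ is
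\[
\sum c_mY_m+\sum r_mY_m-\eta\theta\sum_iY_{e_i},
\]
where the $r_m$ are non-negative and vanish outside the support of $\theta$.
\end{lemma}

\begin{proof}
Let $B=\sum c_m\,m\otimes m$, a field of quadratic forms on $W_x$ along $A$. Its restriction to the tangent space at $a\in A$ is $\sum c_m(dh_m)^2$. The Hermitian part of this form vanishes by hypothesis, so it is the real part of a complex quadratic form. Hence there is $\lambda_a\in M_x\otimes\RR$ such that the function $\langle\lambda_a,\Log_x\rangle$ has a critical point at $a$, with Hessian $-B|_{T_aA}$. We can take $\lambda_a$ smooth in $a$ and compactly supported in $O$.

Let $y\mapsto a(y)$ be the nearest point retraction onto $A$. Put
\[
u_0(y)=\langle\lambda_{a(y)},\,y-a(y)\rangle ,
\]
cut off away from $A$. Then $u_0=0$ on $A$. Since $\lambda_a$ annihilates $T_aA$, we have $du_0=\lambda_a$ at $a$. Differentiating the identity $u_0\circ\Log_x=0$ twice gives $\Hess u_0=B$ on $TA$.

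Next let $w=\chi\,\dist(\cdot,A)^2$. Here $\chi\ge0$ is a smooth function supported in a small neighbourhood of a compact subset of $O$, and equal to $1$ near the supports of $B$ and $\lambda$. Along $A$ the Hessian of $w$ is non-negative, and where $\chi=1$ its kernel is exactly $TA$. Put $u=u_0+Kw$. The form $\Hess u_0-B$ restricts to zero on $TA$. So for $K$ large the field
\[
P=\Hess u-B+\eta\theta\sum e_i\otimes e_i
\]
is positive definite on $O$. Outside a compact subset of $O$ it equals $\eta\theta\sum e_i\otimes e_i$.

Rational directions are dense, so each positive definite form is interior to a cone spanned by finitely many $m\otimes m$. With a partition of unity we get $P=\sum r_m\,m\otimes m$ on $A$, with smooth $r_m\ge0$. This is the required decomposition of $\Hess u$ along $A$. Extend its coefficients to compactly supported functions on $W_x$. The difference between $\Hess u$ and the extended sum vanishes on $A$. Expand it in a fixed basis of forms $m\otimes m$, and add the coefficients to the marking.
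\end{proof}

\subsection{Proof of Theorem \ref{A}}

We first prove (1). Adding a small multiple of $\omega^q$, with $\omega$ in an ample class, we may assume that $T$ is strictly positive.

\medskip\noindent\textbf{Step 1: a marked form for $T$.}
By (C1), the covectors $\partial h_m(x)$, $m\in M_x$, form a group containing a lattice in the space of $(1,0)$-forms at $x$. Their directions are therefore dense. In particular, the products $\beta_J(x)$ with $J\subset M_x$ span the real forms of each bidegree $(r,r)$.

The marked function of kind (b) on $\mathcal S_j$ gives a smooth closed form on $X$ in the class $c_1(L_j)$. By hypothesis and the $\partial\bar\partial$-lemma, $T$ is a polynomial in these forms plus $dd^c\Phi$, for a smooth real $(q-1,q-1)$-form $\Phi$. With a partition of unity, write $\Phi$ as a finite sum of terms $f\beta_J$, where $f\in C_c^\infty(U_x)$ and $J\subset M_x$. Then $dd^c(f\beta_J)=dd^cf\wedge\beta_J$.

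By (C1), $f$ extends to a compactly supported function on $W_x$, and we mark this function in any way. On the support of its marking, $\beta_m=dd^c\varrho(h_m)$ for $m\in J$, provided $\varrho''=1$ on a large enough interval. We obtain a marked form $\Psi$ with $F^*\Psi=T$ on $U$. The coefficients of its symbol $s$ extend smoothly to $X$. Near a point $x$, only variables $Y_m$ with $m\in M_x$ occur in $s$.

\medskip\noindent\textbf{Step 2: comparison with a non-negative symbol.}
Fix $x$. By density of the directions, there is a finite set $\mathcal N\subset M_x$ with these properties.
\begin{itemize}
\item It contains a basis of $M_x$ and all the $m$ that occur in $s$ near $x$.
\item The form $T(x)$ is interior to the cone spanned by the $\beta_I(x)$, $I\subset\mathcal N$.
\item The $\beta_m(x)$, $m\in\mathcal N$, span $H$. Their squares span the same subspace of $\Sym^2H$ as the squares in Lemma \ref{linalg}.
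\end{itemize}
These conditions persist on a neighbourhood $O$ of $x$, which we take as in Section 4.2. On $O$, after shrinking, $T$ is the form of a smooth symbol $s^+$ with non-negative coefficients in the variables $\mathcal N$. The form of $s^+-s$ is zero.

By Lemma \ref{linalg}, at each point of $O$ the symbols of degree $q$ with zero form are the sums of terms $c\,Y_J$, where $c$ is a symbol of degree one with zero form and $|J|=q-1$. The linear maps involved have constant rank, so the same holds for smooth symbols.

Cover $X$ by finitely many such sets $O_\alpha$, with data $\mathcal N_\alpha$, $s^+_\alpha$, $\theta_\alpha$, and take a partition of unity $\chi_\alpha$. We get
\begin{equation}\label{difference}
\sum_\alpha\chi_\alpha s_\alpha^+-s=\sum_{\alpha,J}c^{\alpha,J}\,Y_J .
\end{equation}
Here $J\subset\mathcal N_\alpha$, and each $c^{\alpha,J}$ is a symbol of degree one with zero form and compact support in $O_\alpha$.

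\medskip\noindent\textbf{Step 3: correction.}
Choose $\varrho$ such that $\varrho''(h_m)=1$ on the support of $\theta_\alpha$, for all $\alpha$ and all $m\in\mathcal N_\alpha$. Given $\eta>0$, apply Lemma \ref{relation} to each $c^{\alpha,J}$, with the basis $e_i$ taken in $\mathcal N_\alpha$. Call the result $u^{\alpha,J}$, and set
\[
\Psi_\eta=\Psi+\sum_{\alpha,J}u^{\alpha,J}\prod_{m\in J}\varrho(h_m)+K\eta\,\Xi,
\qquad
\Xi=\Big(\sum_{m\in\bigcup\mathcal N_\alpha}\varrho(h_m)\Big)^{q}.
\]
By \eqref{difference}, the symbol of the first two terms on the amoeba is
\[
\sum_\alpha\chi_\alpha s_\alpha^++(\text{non-negative terms})-\eta\sum_{\alpha,J,i}\theta_\alpha Y_{e_i}Y_J .
\]
The symbol of $\Xi$ is non-negative, and its coefficient at each non-zero $Y_{e_i}Y_J$ is at least $1$ on the support of $\theta_\alpha$. So there is a constant $K$, independent of $\eta$, for which the symbol of $\Psi_\eta$ is non-negative on the amoeba.

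Each $u^{\alpha,J}$ vanishes on the amoeba, so
\[
F^*\Psi_\eta=T+K\eta\,F^*\Xi .
\]
By Lemma \ref{limit}, this is a limit of tropical currents. The current $F^*\Xi$ has finite mass and does not depend on $\eta$. Letting $\eta\to0$ proves (1).

\medskip
We turn to (2). The condition on the class is necessary by Lemma \ref{pullback}, since algebraic classes span a closed subspace that is preserved by direct images. Conversely, suppose that the class of $T$ is algebraic. It is then a real combination of components of Chern characters of algebraic vector bundles \cite[Example 15.2.16]{Ful}. Let $\pi:X'\to X$ be the fibre product of their flag bundles, of relative dimension $r$. By the splitting principle, the class of $\pi^*T$ is a polynomial in divisor classes.

Let $\omega'$ be a K\"ahler form in an ample class on $X'$. The form $T'=\pi^*T\wedge\omega'^{\,r}$ is smooth, closed, positive and of bidimension $(p,p)$. By (1) it is a limit of tropical currents on $X'$. Its direct image is a positive constant multiple of $T$. \qed

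\section{Extremal currents}

Let $G$ be a positive closed current of bidegree $(q,q)$ on a complex torus $\CC^n/\Lambda$. Write $\langle G\rangle$ for its \textbf{mean}, the constant form in its class. Put
\[
Z(G)=\{\langle S\rangle: S\text{ is a part of }G\}.
\]
If $T_j\to T$ on any manifold, a \textbf{limit part} of the sequence is a cluster value of a sequence of parts of the $T_j$. It is a part of $T$. In particular, $Z(G)$ is compact and upper semicontinuous in $G$.

\begin{definition}
A constant positive form $c$ is \textbf{rigid} if for every $\eta>0$ there is a positive closed current $G$ on some torus such that $\langle G\rangle=c$ and $Z(G)$ lies within $\eta$ of the segment $[0,c]$.
\end{definition}

By convolution and semicontinuity, $G$ can be taken smooth. The lattice is arbitrary, so rigidity is invariant under linear changes of coordinates. We shall prove that every strictly positive form is rigid.

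\subsection{Two adjacent planes}

A complex $p$-plane $P\subset\CC^n$ determines, up to a positive factor, a decomposable positive $(q,q)$-form. Two $p$-planes are \textbf{adjacent} if their intersection has dimension $p-1$.

\begin{lemma}\label{two}
A non-negative combination of the forms of two adjacent planes is rigid.
\end{lemma}

\begin{proof}
Put $\gamma_j=i\,dz_j\wedge d\bar z_j$. In suitable coordinates $z_0,\dots,z_{n-1}$, the combination is $0$, or $\gamma_1\wedge\dots\wedge\gamma_q$, or
\[
(\gamma_0+\gamma_1)\wedge\gamma_2\wedge\dots\wedge\gamma_q .
\]
Let $E=\CC/\ZZ[i]$. In the second case take for $G$ a multiple of a coordinate subtorus of $E^n$. In the third, take a multiple of $\Gamma\times\{\text{point}\}\times E^{p-1}$, where $\Gamma\subset E^2$ is an irreducible curve whose class is proportional to $\gamma_0+\gamma_1$. These currents are extremal, so $Z(G)$ is a segment.
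\end{proof}

\subsection{Inserting a periodic structure}

\begin{lemma}\label{insert}
Let $T$ and $\gamma$ be smooth closed positive $(q,q)$-forms on a compact K\"ahler manifold, with $\gamma$ strictly positive. Suppose that $T(x)$ is rigid for all $x$ in an open set $\Omega$. Then there are numbers $\kappa_j\to0$ and smooth closed positive forms $T_j\to T$ such that:
\begin{enumerate}
\item $T_j$ is cohomologous to $(1-\kappa_j)T+\kappa_j\gamma$;
\item every limit part of $(T_j)$ equals $fT$ on $\Omega$, for some measurable $f$ with $0\le f\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Up to a null set, $\Omega$ is a finite disjoint union of open subsets of coordinate charts, and we work in these. Fix $\eta>0$ and put $\tilde T=(1-\kappa)T+\kappa\gamma$. Let $\Omega_\kappa$ be the set of $x\in\Omega$ for which there is a smooth closed positive form $G$ on a torus such that:
\begin{itemize}
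\item $\tilde T(x)-\langle G\rangle$ is strictly positive;
\item $Z\big(G+\tilde T(x)-\langle G\rangle\big)$ lies in the open $\eta$-neighbourhood of $[0,T(x)]$.
\end{itemize}
By semicontinuity, the same $G$ works at all nearby points. Each $x\in\Omega$ lies in $\Omega_\kappa$ for all small $\kappa$: take $G=(1-\kappa)G_x$, with $G_x$ given by the rigidity of $T(x)$.

So we can choose $\kappa<\eta$ and finitely many disjoint balls $B$, on the closure of each of which a single form $G_B$ works, and cut-off functions $\chi_B\in C_c^\infty(B,[0,1])$, such that the interiors of the sets $\{\chi_B=1\}$ cover $\Omega$ up to volume $\eta$. Write $G_B=\langle G_B\rangle+dd^c\Phi_B$ with $\Phi_B$ periodic. For a periodic form $\alpha$, let $\alpha^\varepsilon$ be the form whose coefficients are those of $\alpha$ evaluated at $z/\varepsilon$. Put
\[
T^\varepsilon=\tilde T+\sum_Bdd^c\big(\varepsilon^2\chi_B\Phi_B^\varepsilon\big)
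=\tilde T+\sum_B\chi_B\big(G_B^\varepsilon-\langle G_B\rangle\big)+O(\varepsilon).
\]
For small $\varepsilon$ this form is positive. It is cohomologous to $\tilde T$ and converges weakly to $\tilde T$.

Let $S=\lim S^\varepsilon$ be a limit part of $(T^\varepsilon)$. Since $0\le S\le\tilde T$, its coefficients are bounded measurable functions. Let $\psi\ge0$ be a smooth function of integral one, supported where $\chi_B=1$. Define a current $\hat S^\varepsilon$ on the torus of $G_B$ by
\[
\hat S^\varepsilon(\alpha)=S^\varepsilon(\psi\,\alpha^\varepsilon).
\]
We have $(d\alpha)^\varepsilon=\varepsilon\,d(\alpha^\varepsilon)$ and $S^\varepsilon$ is closed. Hence $\hat S^\varepsilon(d\alpha)=-\varepsilon S^\varepsilon(d\psi\wedge\alpha^\varepsilon)\to0$, and any cluster value $\hat S$ is closed. After multiplication by the volume of the torus, $\hat S$ has mean $\int\psi S$ and satisfies
\[
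0\le\hat S\le G_B-\langle G_B\rangle+\int\psi\,\tilde T .
\]
Let $\psi$ concentrate at a Lebesgue point $x$ of $S$. We get $S(x)\in Z\big(G_B+\tilde T(x)-\langle G_B\rangle\big)$. Therefore
\begin{equation}\label{nearsegment}
\int_\Omega\dist\big(S(x),[0,T(x)]\big)\,dx=O(\eta).
\end{equation}

By compactness, for small $\varepsilon$ every part of $T^\varepsilon$ is within $\eta$ of such an $S$, for a fixed distance defining the weak topology. We may also assume that $T^\varepsilon$ is within $\eta$ of $\tilde T$. Let $T_j$ be such a form $T^\varepsilon$ for $\eta=1/j$. The left side of \eqref{nearsegment} is convex in $S$, and weakly lower semicontinuous on uniformly bounded forms. So it vanishes for every limit part of $(T_j)$.
\end{proof}

\subsection{Constant forms}

\begin{proposition}\label{rigid}
Every strictly positive constant $(q,q)$-form $c$ is rigid.
\end{proposition}

\begin{proof}
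We work on $\CC^n/\ZZ[i]^n$.

\medskip\noindent\textbf{Step 1: a tree of subtori.}
Planes defined over $\mathbb Q(i)$ are dense, so $c$ is interior to the cone spanned by the forms of finitely many such planes $P_1,P_2,\dots$, which we take distinct. Any two such planes are joined by a chain of adjacent ones. After adding planes, we may assume that the adjacency graph is connected, and that $P_1$ has $q$ neighbours which together with $P_1$ span $\CC^n$. Since $c$ is interior, it is a combination of the forms of all these planes with strictly positive coefficients.

Choose a spanning tree of the graph that contains those $q$ edges. Starting at $P_1$, choose translated subtori $A_j$ with directions $P_j$ as follows. If $j$ is the parent of $k$ in the tree, let $A_k$ pass through a general point $x_{jk}$ of $A_j$. As the directions are distinct, we can arrange that $x_{jk}$ lies on no subtorus other than $A_j$ and $A_k$. Choose small disjoint balls $B_{jk}$ centred at these points, whose closures meet no other subtorus.

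Fix $\eta>0$. The complement of the other subtori in $A_j$ is connected. Choose a connected, relatively compact open subset $A'_j$ of this complement, such that $A_j\setminus A_j'$ has volume less than $\eta$ and $A_j'$ meets each ball centred on $A_j$ in its inner half.

Let $D_j$ be the ball of radius $r$ in $P_j^\perp\simeq\CC^n/P_j$. Let $\tau_j$ be the average of the translates of $[A_j]$ against a smooth probability density that is positive exactly on $D_j$. There are $w_j>0$ such that $T=\sum w_j\tau_j$ has mean $c$. Put
\[
\Omega=\bigcup(A_j'+D_j)\ \cup\ \bigcup B_{jk}.
\]
For small $r$, only $\tau_j$ is non-zero on $A_j'+D_j$, and only $\tau_j$ and $\tau_k$ can be non-zero on $B_{jk}$. By Lemma \ref{two}, $T$ is rigid at every point of $\Omega$. Lemma \ref{insert} with $\gamma=c$ gives forms $T_l\to T$ of mean exactly $c$, whose limit parts are of the form $S=fT$ on $\Omega$.

\medskip\noindent\textbf{Step 2: the function $f$ is constant.}
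Since $S$ is closed, $df\wedge T=0$ on $\Omega$. In the coordinates of Lemma \ref{two} we have locally
\[
T=(a\gamma_1+b\gamma_0)\wedge\gamma_2\wedge\dots\wedge\gamma_q,\qquad a,b\ge0,
\]
where $a$ is the density of $w_j\tau_j$. Taking components of $df\wedge T$ shows that, on the open set where $\tau_j\ne0$, the derivatives of $f$ along $P_j$ vanish.

The set $A_j'$ is connected. Each translate of $P_j$ by $D_j$ meets $B_{jk}$ in a convex set, which meets $A'_j+D_j$. So there is a function $f_j$ on $D_j$ such that $f=f_j$ on $A_j'+D_j$, and also on the part of each $B_{jk}$ where $\tau_j\neq0$.

The balls $D_j$ and $D_k$ project onto the same ball in $\CC^n/(P_j+P_k)$. For small $r$, the region of $B_{jk}$ where $\tau_j$ and $\tau_k$ are both non-zero maps onto the fibre product of $D_j$ and $D_k$ over that ball. On this region $f_j=f_k$. Hence $f_j$ and $f_k$ are almost everywhere pull-backs of one function on that ball.

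It follows that $f_1$ is invariant in $q$ independent complex directions, so it is a constant $\lambda\in[0,1]$. Moving along the tree, we find $f_j=\lambda$ for all $j$. Thus $S=\lambda T$ on $\Omega$.

The mass of $T$ outside $\Omega$ is $O(\eta)$, so $\langle S\rangle=\lambda c+O(\eta)$. Therefore $Z(T_l)$ lies within $O(\eta)$ of $[0,c]$ for large $l$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $\mathcal K$ be the closure in the statement, a compact metric space. For $T\in\mathcal K$, put
\[
\delta(T)=\max\big\{\dist(S,\|S\|\,T): S\text{ is a part of }T\big\}.
\]
This function is upper semicontinuous, and it vanishes exactly at the extremal currents. By Baire's theorem, it suffices to show that each open set $\{\delta<\eta\}$ is dense in $\mathcal K$.

Smooth strictly positive forms are dense in $\mathcal K$, so let $T$ be one. By Proposition \ref{rigid}, Lemma \ref{insert} applies with $\Omega=X$ and $\gamma=T$. It gives $T_j\to T$ in $\mathcal K$, all of whose limit parts are closed currents $fT$. Since $T$ is strictly positive and $q<n$, the bundle map $\xi\mapsto\xi\wedge T$ on $1$-forms is injective. So $df\wedge T=0$ implies that $f$ is constant. Hence $\delta(T_j)\to0$.
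\end{proof}

\section{Currents on $\CP^n$ and approximations}

On a homogeneous projective manifold, averaging a current over automorphisms close to the identity gives smooth approximations in the same class. So the two theorems apply there to all positive closed currents.

\begin{corollary}\label{cor-Pn}
There is a linear embedding $F:\CP^n\to\CP^N$ such that, for every $1\le p\le n-1$:
\begin{enumerate}
\item the tropical currents $F^*\TT(V)$ are dense in $SPC^p(\CP^n)$;
\item the extremal currents whose support lies in the support of one of these tropical currents are dense in $SPC^p(\CP^n)$.
\end{enumerate}
\end{corollary}

\begin{proof}
In Section \ref{charts} take only $L_0=\mathcal O(1)$. The map $F$ is then linear, and it does not depend on the current to be approximated. This gives (1).

Let $\mathcal E$ be the set of currents of mass one described in (2). The currents of mass one supported in a given closed set form a closed face. By the Krein--Milman theorem, each normalized tropical current thus lies in the closed convex hull of $\mathcal E$. By (1), this hull consists of all the currents of mass one. By Milman's theorem, the closure of $\mathcal E$ contains all the extreme points, and these are dense by Theorem \ref{B}.
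\end{proof}

In particular, a closed convex cone of currents on $\CP^n$ contains $SPC^p(\CP^n)$ as soon as it contains these tropical currents. Babaee asked in \cite{Bab} how the construction extends to infinite tropical cycles. If these are understood as weak limits and linear sections are allowed, the extension gives every positive closed current.

\begin{corollary}\label{cor-Hodge}
For a projective manifold $X$, the following are equivalent.
\begin{enumerate}
\item The Hodge conjecture holds for $H^{2q}(X,\mathbb Q)$.
\item Every smooth closed positive $(q,q)$-form whose class is a real combination of rational $(q,q)$-classes is a weak limit of direct images of tropical currents.
\end{enumerate}
\end{corollary}

\begin{proof}
Theorem \ref{A}(2) shows that (1) implies (2). For the converse, represent a rational $(q,q)$-class by a smooth closed real $(q,q)$-form $\alpha$, and let $\omega$ be a K\"ahler form in an integral class. For a large integer $C$, the form $\alpha+C\omega^q$ is positive. By (2) and Theorem \ref{A}(2), the class of $\alpha$ is a real combination of algebraic classes. Being rational, it is a rational combination of them.
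\end{proof}

Theorem \ref{B} also shows that the phenomenon found in \cite{BH} is the typical one. The obstruction below is theirs, but no special example is needed.

\begin{corollary}
On $X=\CP^2\times\CP^2$, with hyperplane classes $H_1,H_2$, consider the non-empty open set of currents $T\in SPC^2(X)$ such that
\[
(T\cdot H_1H_2)^2<(T\cdot H_1^2)(T\cdot H_2^2).
\]
The limits of effective cycles are nowhere dense in this set.
\end{corollary}

\begin{proof}
The set contains the sum of a fibre of each projection. The limits of effective cycles form a closed set, so by Theorem \ref{B} it suffices to show that no extremal $T$ satisfying the inequality is such a limit. If it were, Milman's theorem would make it a limit of multiples of irreducible surfaces. These satisfy the opposite weak inequality, by the Hodge index theorem.
\end{proof}

Our tropical cycles are effective only near the amoeba, and on a general manifold we treat only limits of smooth forms. This leaves the following questions.

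\begin{problem}
Does Corollary \ref{cor-Pn} hold with tropical cycles that are effective on all of $\RR^N$, if the map $F$ is allowed to vary?
\end{problem}

\begin{problem}
On a projective manifold that is not homogeneous, which singular positive closed currents are limits of direct images of tropical currents?
\end{problem}

\begin{problem}
Is there a combinatorial criterion for a tropical current $F^*\TT(V)$ to be a limit of effective analytic cycles?
\end{problem}

\begin{thebibliography}{99}

\bibitem{AB} K. Adiprasito, F. Babaee: \textit{Convexity of complements of tropical varieties, and approximations of currents}, Math. Ann. \textbf{373} (2019); \texttt{arXiv:1711.02045}.

\bibitem{All} G. Allaire: \textit{Homogenization and two-scale convergence}, SIAM J. Math. Anal. \textbf{23} (1992), 1482--1518.

\bibitem{Bab} F. Babaee: \textit{Complex tropical currents, extremality, and approximations}, \texttt{arXiv:1403.7456}.

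\bibitem{BD} F. Babaee, T.-C. Dinh: \textit{Continuity of the superpotentials and slices of tropical currents}, \texttt{arXiv:2506.09828}.

\bibitem{BH} F. Babaee, J. Huh: \textit{A tropical approach to a generalized Hodge conjecture for positive currents}, Duke Math. J. \textbf{166} (2017); \texttt{arXiv:1502.00299}.

\bibitem{CLD} A. Chambert-Loir, A. Ducros: \textit{Formes diff\'erentielles r\'eelles et courants sur les espaces de Berkovich}, \texttt{arXiv:1204.6277}.

\bibitem{Dem82} J.-P. Demailly: \textit{Courants positifs extr\^emaux et conjecture de Hodge}, Invent. Math. \textbf{69} (1982), 347--374.

\bibitem{Dem12} J.-P. Demailly: \textit{Analytic methods in algebraic geometry}, International Press, 2012.

\bibitem{DemBook} J.-P. Demailly: \textit{Complex analytic and differential geometry}, online book.

\bibitem{Ful} W. Fulton: \textit{Intersection theory}, second edition, Springer, 1998.

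\bibitem{GK} W. Gubler, K. K\"unnemann: \textit{A tropical approach to nonarchimedean Arakelov geometry}, Algebra Number Theory \textbf{11} (2017), 77--180.

\bibitem{Lag} A. Lagerberg: \textit{Super currents and tropical geometry}, Math. Z. \textbf{270} (2012), 1011--1050.

\bibitem{Lel} P. Lelong: \textit{\'El\'ements extr\'emaux sur le c\^one des courants positifs ferm\'es}, Lecture Notes in Math. \textbf{332}, Springer, 1973, 112--131.

\bibitem{Nash} J. Nash: \textit{$C^1$ isometric imbeddings}, Ann. of Math. \textbf{60} (1954), 383--396.

\bibitem{Phe} R. R. Phelps: \textit{Lectures on Choquet's theorem}, second edition, Lecture Notes in Math. \textbf{1757}, Springer, 2001.

\end{thebibliography}
\end{document}
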